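\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\title[Singular times in the planar Stefan problem]{Finiteness of singular times for the Stefan problem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns the singularities of the one-phase Stefan problem in two space dimensions. Figalli, Ros-Oton and Serra showed that the singular times form a set of Hausdorff dimension zero. We prove that they are locally finite: every singular point is isolated, or lies on a real analytic arc that melts at a single instant. The proof reduces the problem to a lower bound for an effective thickness function on the interface.
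\end{abstract}

\maketitle

\section{Introduction}

The classical Stefan problem describes ice at zero degrees melting in water. After integrating the temperature in time, it is locally equivalent to
\begin{equation}\label{eq:stefan}
\partial_tu-\Delta u=-\chi_{\{u>0\}},\qquad u\ge0,\qquad \partial_tu\ge0,\qquad \partial_tu>0\ \text{ in }\{u>0\},
\end{equation}
in $\Omega\times(0,T)$, where $\Omega\subset\R^n$ is open. The ice is the contact set $\{u=0\}$. By the work of Caffarelli \cite{C77,C78}, at each free boundary point $(X_0,t_0)$ the rescalings $r^{-2}u(X_0+rX,t_0+r^2t)$ behave in one of two ways. At a \emph{regular} point they converge to a half-space solution $\frac12(e\cdot X)_+^2$, and the free boundary is smooth nearby \cite{KN77}. At a \emph{singular} point they converge to a polynomial $\frac12X\cdot MX$ with $M\ge0$ and $\operatorname{tr}M=1$; this limit is unique \cite{Bl,LM}. We write $\Sigma$ for the set of singular points, which is relatively closed.

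Singularities must occur whenever a piece of ice breaks or disappears. This raises a basic question: \emph{how often can the interface be singular?}

Figalli, Ros-Oton and Serra proved that in $\R^3$ it is smooth at almost every time \cite{FRS20}. In \cite{FRS24} they showed that $\Sigma$ has parabolic dimension at most $n-1$, and that $u$ has a $C^\infty$ expansion at all singular points outside a set of parabolic dimension at most $n-2$. In the plane they deduced the following.

\begin{thmA}[\cite{FRS24}]
Let $n=2$ and let $u$ solve \eqref{eq:stefan}. Then the set of times $t$ for which $\Sigma$ meets $\Omega\times\{t\}$ has Hausdorff dimension zero.
\end{thmA}

This allows singular times to accumulate, and even to form a Cantor set. Expansions alone cannot rule this out, since they do not see quantities that vanish to infinite order. For the stationary obstacle problem in the plane, Sakai \cite{S91,S93} excluded such behavior by means of the Schwarz function. That tool is not available for the heat equation, whose local solutions need not be analytic in time.

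Our purpose is to determine the local structure of $\Sigma$ in the plane, with no assumption on the initial or boundary data.

\begin{theorem}\label{thm:main}
Let $n=2$, let $u$ solve \eqref{eq:stefan}, and let $(X_0,t_0)\in\Sigma$. Then one of the following holds.
\begin{enumerate}
\item $(X_0,t_0)$ is an isolated point of $\Sigma$.
\item Near $(X_0,t_0)$, the set $\Sigma$ is an embedded real analytic arc in $\Omega\times\{t_0\}$. For $t<t_0$ the ice is locally the region between two smooth graphs, and for $t>t_0$ it is locally empty.
\end{enumerate}
\end{theorem}

Both alternatives occur in radial solutions. A disc shrinks to a point, and an annulus heated from both sides collapses onto a circle.

\begin{corollary}\label{cor:main}
Let $n=2$. For every compact $\mathcal K\subset\Omega\times(0,T)$, the set $\Sigma\cap\mathcal K$ meets only finitely many time slices. If $0<t_1<t_2<T$ and $\{u(\cdot,t_1)=0\}$ is compact, then $\Sigma\cap\{t_1\le t\le t_2\}$ consists of finitely many points and closed analytic curves, each contained in one time slice.
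\end{corollary}

The hard case is a thin layer of ice that melts almost simultaneously along its length. While the layer has no holes, its two sides evolve independently and are analytic in space. We continue each side on its own past the first hole and call their signed distance at time $t_0$ the \emph{thickness function}. Holes that open at distance $d$, within a time $m$ before $t_0$, change this function only by $e^{-cd^2/m}$. In the other direction, if the thickness function is very small near $X_0$, then analyticity makes it small on almost the whole interval, and this delays the holes. We iterate the two facts on intervals whose lengths decrease by a summable amount. The outcome is a lower bound, Lemma~\ref{lem:lower}, which shows that the thickness either vanishes identically or behaves like a monomial. In the latter case the tips of the ice are modelled on travelling waves, and these are regular.

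\begin{remark}
The argument uses that the layer is one-dimensional, and we make no claim for $n\ge3$.
\end{remark}

The closest earlier work is \cite{FRS24}. We use its second blow-up theorem, recalled in Lemma~\ref{lem:FRS}. The picture of a thin layer as two independent regular fronts, and the cubic test function in \eqref{eq:I}, also come from there. We further use Caffarelli's directional monotonicity argument \cite{C98}, the hodograph transform of Kinderlehrer and Nirenberg \cite{KN77,KN78}, and Angenent's parameter trick \cite{An}. Combining holomorphic approximation with the two-constants theorem is classical in the theory of quasianalytic functions, and the summable shrinking of intervals is in the spirit of Borel's growth lemma. For the rates at which radial pieces of ice disappear, see \cite{HV,HR}.

The paper is arranged as follows. Section~\ref{sec:nondeg} treats the points where $M$ is invertible. Section~\ref{sec:prelim} reduces the remaining case to cubic points and constructs the thickness function. Section~\ref{sec:proof} contains the lower bound and the proofs of the main results. Two technical lemmas are proved in the appendices.

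\section{The case of a nondegenerate blow-up}\label{sec:nondeg}

From now on $n=2$ and $X=(x,y)$. We put
\[
Q_r(X_0,t_0)=B_r(X_0)\times(t_0-r^2,t_0],\qquad Q_r=Q_r(0,0).
\]
We recall that the blow-up depends continuously on the singular point, and that the rescalings converge to it in $Q_1$ uniformly on compact subsets of $\Sigma$; see \cite{Bl,LM,FRS24}.

\begin{proposition}\label{prop:nondeg}
A singular point whose matrix $M$ is positive definite is isolated in $\Sigma$.
\end{proposition}

\begin{proof}
By the facts just recalled, there is $r>0$ such that every singular point $(X_1,t_1)$ close to the given one satisfies $u(\cdot,t_1)>0$ in $B_r(X_1)\setminus\{X_1\}$. Hence $u>0$ almost everywhere in $B_r(X_1)\times(t_1,t_1+r^2)$. In this cylinder $\partial_tu$ is therefore caloric, and it is positive by the strong maximum principle. So $u>0$ in the whole cylinder. Two distinct singular points close to each other cannot both have these properties.
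\end{proof}

\section{Degenerate blow-ups: notation and preliminary constructions}\label{sec:prelim}

We now assume that the origin is a singular point with blow-up $p=y^2/2$, and we set $\rho=(|X|^2+|t|)^{1/2}$. Constants $c,C$ may depend on $u$, but never on the scale.

By a \emph{solution} we mean a function $U\ge0$ with $\partial_tU-\Delta U=-\chi_{\{U>0\}}$ and $\partial_tU\ge0$. Any two solutions satisfy $(U-U')(\Delta-\partial_t)(U-U')\ge0$. In particular, $|U-U'|$ is subcaloric. We use two standard consequences of the maximum principle. The first is nondegeneracy:
\begin{equation}\label{eq:nondeg}
U\le r^2/6\ \text{ in }Q_r(P)\quad\Longrightarrow\quad U(P)=0 .
\end{equation}
For the second, let $v\le B$ be subcaloric in a rectangle during a time interval of length $m$, with $v\le0$ at the initial time and $B\ge0$. Then
\begin{equation}\label{eq:gauss}
v\le 4Be^{-d^2/4m}\quad\text{at distance at least $d$ from the sides.}
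\end{equation}

\subsection{Flat solutions and the linearized problem}
We say that $U$ is \emph{$\sigma$-flat} in $Q_r(X_0,t_0)$ in the direction $e$ if $|U-\frac12(e\cdot(X-X_0))_+^2|\le\sigma r^2$ there.

\begin{lemma}\label{lem:flat}
There are universal $\sigma_0,r_0>0$ with the following property. Let $U$ be a solution that is $\sigma$-flat in $Q_1$ in the direction $e_y$, with $\sigma\le\sigma_0$. Then the following hold in $Q_{1/2}$.
\begin{enumerate}
\item $\{U>0\}=\{y>g(x,t)\}$. The derivatives of order $k\ge0$ of $g$, and of $U-p$ on $\{y\ge g\}$, are bounded by $C_k\sigma$.
\item Each $g(\cdot,t)$ extends holomorphically to $\{|z|\le r_0\}$, where $|g|\le C\sigma$.
\item If $U'$ is another $\sigma_0$-flat solution, the derivatives of order $k\ge0$ of $g-g'$ are bounded by $C_k\sup_{Q_1}|U-U'|$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:flat}. By (1) and Taylor's formula, $U$ is $C\sigma r$-flat in $Q_r(P)$ for every free boundary point $P\in Q_{1/4}$ and every $r\le1/4$, in a direction within $C\sigma$ of $e_y$.

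The next lemma shows that a layer of ice survives a perturbation of the solution.

\begin{lemma}\label{lem:sep}
Let $U_\pm$ be solutions in $Q_{2d}(P)$, where $P=(x_0,y_0,t_0)$, with $\{U_\pm>0\}=\{\pm(y-g_\pm)>0\}$ and $\frac12\le\partial_{yy}U_\pm\le2$ on these sets. Let $v$ be a solution such that
\[
v\le U_++U_-+E\quad\text{and}\quad U_\pm\le d^2\qquad\text{in }Q_d(P),
\]
where $E\le d^2/20$. Put $s=20E/d$. If $g_+-g_-\ge2s$ in $Q_d(P)$, and $g_-+s\le y_0\le g_+-s$ at $(x_0,t_0)$, then $v(P)=0$.
\end{lemma}

\begin{proof}
Let $W=U_+(x,y+s,t)+U_-(x,y-s,t)$ and $\kappa=E/d^2$. The two terms of $W$ have disjoint positivity sets, so $(\Delta-\partial_t)W\le1$. Since $\pm\partial_y\sqrt{U_\pm}\ge1/4$ where $U_\pm>0$, we have $W\ge(1+10\kappa)(U_++U_-)$. Hence
\[
\Psi=(1-5\kappa)W+\kappa\bigl(|X-X_0|^2+t_0-t\bigr),\qquad X_0=(x_0,y_0),
\]
dominates $v$ on the parabolic boundary of $Q_d(P)$. Moreover, $\Psi\ge0$ and $(\Delta-\partial_t)\Psi\le1$. By comparison, $v(P)\le\Psi(P)=0$.
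\end{proof}

A \emph{Signorini solution} is a continuous supercaloric function $q$ that is nonnegative on $\{y=0\}$ and caloric outside $\Lambda=\{y=0,\ q=0\}$. Its odd part $q_o$ in $y$ is caloric, and its even part $q_e$ is again a Signorini solution. The gradient $\nabla q_e$ is continuous on $\{y\ge0\}$; see \cite{AU,DGPT}. On $\{y=0^+\}$ we have $\partial_yq_e\le0$, with equality outside $\Lambda$.

If $q,q'$ are Signorini solutions, then $q$ is caloric on $\{q>q'\}$. Thus $|q-q'|$ is subcaloric. For solutions of polynomial growth and $s<t$, this gives
\begin{equation}\label{eq:unique}
|q-q'|(X,t)\le\int_{\R^2}|q-q'|(X',s)\,\Gamma(X-X',t-s)\,dX',
\end{equation}
where $\Gamma$ is the heat kernel.

\begin{lemma}\label{lem:crit}
Let $u_j$ be solutions in an open set with $|u_j-p|\le C\varepsilon_j$, where $\varepsilon_j\to0$. Then $\partial_xu_j$ and $\partial_tu_j$ are locally $O(\varepsilon_j)$, and a subsequence of $(u_j-p)/\varepsilon_j$ converges locally uniformly to a Signorini solution $q$. Let $P\in\{y=0\}$, and assume that one of the following holds near $P$, for some $c>0$:
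\[
\textup{(a)}\ \ q>0,\qquad\quad \textup{(b)}\ \ q_e\le-c|y|,\qquad\quad \textup{(c)}\ \ \pm\partial_xq_e\ge c|y|\ \text{ for }y\ne0,
\]
with a fixed sign in \textup{(c)}. Then a fixed neighborhood of $P$ contains no singular point of $u_j$ for large $j$ in this subsequence. In case \textup{(b)}, $u_j$ vanishes near $P$ on the surface $y=-\varepsilon_j\partial_yq_o(x,0,t)$.
\end{lemma}

We prove this in Appendix~\ref{app:crit}.

\subsection{The second blow-up}
The following statement collects the results of \cite{FRS24} that we need: the semiconvexity in time, the growth estimates given by the frequency formula, and the description of second blow-ups in the top stratum.

\begin{lemma}[\cite{FRS24}]\label{lem:FRS}
Near the origin, $\partial_{tt}u\ge-C$. There are $\lambda\in(2,3]$ and numbers $h(r)>0$, with $h(r)\le Cr^\lambda$ and $r^4=o(h(r))$, such that
\[
|u-p|\le Ch(r)(1+\rho/r)^4
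\]
in a fixed cylinder $Q_{r_1}$. Every sequence $r\to0$ has a subsequence along which $(u-p)(rX,r^2t)/h(r)$ converges, locally uniformly in $\{t\le0\}$, to a nonzero parabolically $\lambda$-homogeneous function.
\end{lemma}

Since $|u-p|$ is subcaloric, the rescaled functions obey the same polynomial bound on compact subsets of $\{t>0\}$. Here the lateral boundary contributes only $O(e^{-c/r^2})$, by \eqref{eq:gauss}. Lemma~\ref{lem:crit} then gives subsequential limits $q$ on all of $\R^3$, which we call \emph{second blow-ups}. They are Signorini solutions with $\partial_tq\ge0$ and $\partial_{tt}q\ge0$. By \eqref{eq:unique}, they are $\lambda$-homogeneous for positive times too.

For $\bar x\in\R$ and $t<0$, let $G=\Gamma(X-(\bar x,0),-t)$. The function $\partial_y^3G$ solves the backward heat equation and vanishes on $\{y=0\}$. Green's formula gives
\begin{equation}\label{eq:I}
I_{\bar x}(t):=-\int_{\{y>0\}}q_e\,\partial_y^3G\,dX,\qquad I_{\bar x}'(t)=-\frac{3}{4t^2}\int_{\{y=0\}}q_e\,G\,dx\le0 .
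\end{equation}

\begin{lemma}\label{lem:cubic}
If $\lambda=3$, we may take $h(r)=r^3$. Every second blow-up then satisfies
\begin{equation}\label{eq:cubic}
q_e=\tfrac12|y|\Bigl(\alpha t-\beta x^2+\tfrac{\alpha+2\beta}{6}\,y^2\Bigr)\quad\text{for }t\le0,
\end{equation}
with $c\le\alpha\le C$ and $0\le\beta\le C$.
\end{lemma}

\begin{proof}
For $t\le0$ we have $|u-p|\le C\rho^3$, so the contact set lies in $\{|y|\le C\rho^{3/2}\}$. For large $A$, the function $\varphi=y+A^2y^{3/2}-A\rho^{3/2}$ is subcaloric in $\{y>0,\ t\le0\}$. It is negative on $\{0\le y\le C\rho^{3/2}\}$ when $0<\rho\le\rho_0$, with $\rho_0$ small. The maximum principle in $\{y>0,\ \varphi>0,\ \rho<\rho_0\}$ gives $\partial_tu\ge c\varphi$. The same argument applies for $y<0$. Hence $h(r)\ge cr^3$, and $\partial_tq\ge c|y|$ for $t\le0$.

By homogeneity $I_0$ is constant. So \eqref{eq:I} shows that $q_e=0$ on $\{y=0,\ t<0\}$. The odd extension of $q_e|_{\{y>0\}}$ is then a homogeneous caloric polynomial of degree three, which gives \eqref{eq:cubic}. Finally, $\beta\ge0$ because $\partial_yq_e\le0$ on $\{y=0^+\}$.
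\end{proof}

\begin{proposition}\label{prop:reduce}
Suppose that singular points $(x_j,y_j,t_j)\ne0$ converge to the origin. Then $\lambda=3$ and $|y_j|+|t_j|^{1/2}=o(|x_j|)$. Moreover, every second blow-up along scales comparable to $|x_j|$ has $\beta=0$.
\end{proposition}

\begin{proof}
Rescale by $r_j=\rho(x_j,y_j,t_j)$ and pass to any subsequence along which we obtain a second blow-up and a limit point $P=(\bar x,0,\bar t)\ne0$. None of the conditions of Lemma~\ref{lem:crit} holds at $P$. We must show that $\bar t=0$, $\lambda=3$ and $\beta=0$. We write $q$ for the even part of the blow-up and work in $\{y\ge0\}$.

First, $\partial_tq\not\equiv0$ in $\{t<0\}$. For $\lambda=3$ this follows from Lemma~\ref{lem:cubic}. For $\lambda\in(2,3)$, the odd part vanishes, since it is caloric and homogeneous of noninteger degree. Also, the stationary Signorini problem in the plane has no nonzero homogeneous solution of degree in $(2,3)$; see \cite{PSU}. By homogeneity, the strong maximum principle and Hopf's lemma, we obtain
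\begin{equation}\label{eq:hopf}
\partial_tq\ge cy\quad\text{locally in }\{y>0\},\text{ up to the boundary.}
\end{equation}

In the interior of $\Lambda$, the function $q$ is smooth up to $\{y=0\}$, with $\partial_yq\le0$ and $\partial_{yt}q>0$. So $\partial_yq<0$ there, and (b) holds. Outside $\Lambda$, condition (a) holds. Therefore $P\in\partial\Lambda$, and $q$ and $\nabla q$ vanish at $P$.

Suppose that $\bar x=0$. By scaling, $q$ and $\nabla q$ then vanish at $(0,0,t)$ for all $t$ near $\bar t$. Integrating \eqref{eq:hopf} in time gives a contradiction, so $\bar x\ne0$. The set $\Lambda$ is invariant under scaling and under decreasing $t$. Hence the points with $x\bar x>0$ and $t/x^2<\bar t/\bar x^2$ are interior to $\Lambda$. We now use the identity
\[
x\,\partial_xq=\lambda q-y\,\partial_yq-2t\,\partial_tq .
\]

If $\bar t<0$, then near $P$ we have $q\ge-o(y)$ and $y\,\partial_yq=o(y)$. So $x\,\partial_xq\ge cy$, which is (c).

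If $\bar t>0$, let $s=\bar t/3$. Near $P$ we have $q(x,y,t-s)\le0$, because $(\bar x,0,\bar t-s)$ is interior to $\Lambda$. Convexity in time gives $q\le s\,\partial_tq$. So $-x\,\partial_xq\ge(2t-\lambda s)\partial_tq-o(y)\ge cy$, which is again (c).

Thus $\bar t=0$. Near $P$ and for $t\le0$, the odd extension of $q$ is caloric and smooth. By scaling, $\partial_yq(x,0,0)=0$ for $x$ near $\bar x$. Hence
\[
I_{\bar x}(0^-)=\tfrac12\partial_y^3q(P)=\tfrac12\partial_{yt}q(P)>0 .
\]
If $\lambda<3$, then $I_{\bar x}(t)\to0$ as $t\to-\infty$, which contradicts \eqref{eq:I}. So $\lambda=3$, and $\partial_yq(P)=0$ gives $\beta=0$.
\end{proof}

\subsection{The thickness function}
Assume from now on that $\lambda=3$, and let $u^\ell(X,t)=\ell^{-2}u(\ell X,\ell^2t)$. On any fixed compact set, $|u^\ell-p|+\partial_tu^\ell\le C\ell$ for small $\ell$.

For $1\le L\le4$ let $R_L=[-L,L]\times[-1,1]$. For $0\le m\le1$, we call $(L,m)$ \emph{admissible} if the top and bottom sides of $R_L$ lie in different components of $\{u^\ell(\cdot,-m)>0\}\cap R_L$. This is a closed condition on $m$.

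Given an admissible pair, let $\omega$ be the component containing the top side. We define its two \emph{sheets} on $R_L\times[-2,1]$ as follows. For $t\le-m$ we set
\[
U_+=u^\ell\chi_\omega,\qquad U_-=u^\ell-U_+ .
\]
These are solutions, since $u^\ell$ vanishes on the relative boundary of $\omega$ at such times. For $t>-m$ we continue each sheet separately as a solution, keeping its boundary values on $\partial R_L$ fixed at those of time $-m$. The comparison principle gives
\begin{equation}\label{eq:sheets}
\bigl|U_\pm-\tfrac12(\pm y)_+^2\bigr|\le C\ell,\qquad 0\le\partial_tU_\pm\le C\ell .
\end{equation}
The sum $V=U_++U_-$ is a subsolution whose boundary values do not exceed those of $u^\ell$. Therefore
\begin{equation}\label{eq:overlap}
V\le u^\ell,\qquad(\partial_t-\Delta)(u^\ell-V)\le\chi_{\{U_+>0\}}\chi_{\{U_->0\}} .
\end{equation}

By Lemma~\ref{lem:flat} and \eqref{eq:nondeg}, at a fixed distance from the vertical sides we have
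\begin{equation}\label{eq:graph}
\{U_\pm>0\}=\{\pm(y-g_\pm(x,t))>0\}.
\end{equation}
We call $\delta=g_+-g_-$ the \emph{thickness}. It is nonincreasing in $t$, and it is negative where the sheets overlap.

The construction is consistent in the following sense. Suppose that \eqref{eq:graph} holds over $[-L',L']$ at time $-m$, and that $(L',m')$ is admissible with $m'\le m$. Then the sheets of the two pairs agree in $R_{L'}$ for $t\le-m$.

Let $\eta(\ell)$ be the least $m$ for which $(1,m)$ is admissible. Let $\delta_\ell$ be the thickness of the pair $(1,\eta(\ell))$, and define
\[
D_\ell=\delta_\ell/\ell,\qquad F_\ell=D_\ell(\cdot,0).
\]

\begin{lemma}\label{lem:thick}
There are $r_*\in(0,\frac1{16})$ and $t_*>0$ such that the following hold.
\begin{enumerate}
\item For fixed $m\in(0,1]$, the pair $(4,m)$ is admissible for all small $\ell$.\item $D_\ell$ is bounded in every $C^k$ on $\{|x|\le\frac12,\ |t|\le1\}$. Along a sequence defining a second blow-up, it converges to $\beta x^2-\alpha t$ for $t\le0$. For small $\ell$ and $|t|\le t_*$ we have $\partial_tD_\ell\le-c$.
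\item $F_\ell$ is holomorphic and uniformly bounded on $\{|z|\le4r_*\}$, and
\begin{equation}\label{eq:rec}
|F_{\ell/2}(z)-4F_\ell(z/2)|\le Ce^{-c/\eta(\ell)}\quad\text{for }|z|\le2r_* .
\end{equation}
The right-hand side is read as zero if $\eta(\ell)=0$.
\end{enumerate}
In particular, $\eta(\ell)$ is defined for small $\ell$ and tends to zero.
\end{lemma}

\begin{proof}
By \eqref{eq:cubic}, every second blow-up satisfies (b) at all points of $\{y=0,\ t<0\}$. The last assertion of Lemma~\ref{lem:crit} then gives (1).

The bounds in (2) and (3) follow from \eqref{eq:sheets} and Lemma~\ref{lem:flat}. Since $\partial_yU_\pm=0$ on $\{y=g_\pm\}$, we have $g_\pm/\ell\to-\partial_yq(x,0^\pm,t)$ for $t<0$. This identifies the limit of $D_\ell$. The bound on $\partial_tD_\ell$ follows from $\alpha\ge c$ and the $C^2$ bound.

For \eqref{eq:rec}, note that $\eta(\ell/2)\le4\eta(\ell)$. In the variables of $u^{\ell/2}$, the sheets at the two scales agree for $t\le-4\eta(\ell)$. By \eqref{eq:gauss}, they differ by at most $C\ell e^{-c/\eta(\ell)}$ when $|x|,|y|\le\frac34$ and $t\le0$. Lemma~\ref{lem:flat}(3) gives \eqref{eq:rec} on $[-4r_*,4r_*]$. The two-constants theorem extends it to the disc, with a smaller $c$.
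\end{proof}

\section{Degenerate blow-ups: proof of the main results}\label{sec:proof}

\subsection{Local structure at a cubic point}
We keep the assumption $\lambda=3$ and put
\[
a(\ell)=\max_{|z|\le r_*}|F_\ell(z)| .
\]
The key estimate says that the error in \eqref{eq:rec} never dominates the thickness.

\begin{lemma}[Lower bound for the thickness]\label{lem:lower}
If $\ell$ is small and $\eta(\ell)>0$, then $a(\ell)\ge\exp(-\eta(\ell)^{-1/2})$.
\end{lemma}

We first draw the consequences of this lemma, and prove it afterwards.

\begin{lemma}\label{lem:mono}
Suppose that $a(\ell)>0$ for all small $\ell$. Then, for every $N$ and every $c>0$,
\begin{equation}\label{eq:negl}
e^{-c/\eta(\ell)}=o\bigl(a(\ell)^N\bigr)\quad\text{as }\ell\to0 .
\end{equation}
Moreover, there is $k\ge2$ such that every subsequence of $F_{2^{-i}}/a(2^{-i})$ has a further subsequence converging to $\pm(z/r_*)^k$, locally uniformly in $\{|z|<2r_*\}$.
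\end{lemma}

\begin{proof}
Estimate \eqref{eq:negl} follows from Lemma~\ref{lem:lower}, since $\eta(\ell)\to0$.

Write $F_i$ and $a_i$ for the quantities at $\ell=2^{-i}$, and let $M_i(r)=\max_{|z|\le r}|F_i|$. Since $M_i(4r_*)\le C$, Hadamard's three circles theorem gives $M_i(r_*/4)\ge ca_i^2$. By \eqref{eq:rec}, \eqref{eq:negl} and $\eta(\ell/2)\le4\eta(\ell)$,
\[
a_{i+1}=4M_i(r_*/2)\,(1+o(a_i)),\qquad a_{i+2}=16M_i(r_*/4)\,(1+o(a_i)).
\]
Applying Hadamard's theorem again, we find that $b_i=a_i/a_{i+1}$ satisfies
\[
b_{i+1}\le b_i\,(1+o(a_i)).
\]
The $a_i$ are bounded, and they decrease geometrically along any run of indices with $b_i\ge2$. Hence the $b_i$ are bounded. By \eqref{eq:rec}, the functions $F_i/a_i$ are then bounded on $\{|z|\le2r_*\}$, so they form a normal family.

Equality in Hadamard's theorem holds only for monomials. Let $b$ be a number that is not a power of $2$. By compactness, $b_{i+1}\le b_i-c$ whenever $i$ is large and $b_i$ is close to $b$. The upward steps of $(b_i)$ tend to zero, so the sequence eventually cannot cross $b$ upwards. Therefore $(b_i)$ converges.

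It follows that every limit of $F_i/a_i$ gives equality in Hadamard's theorem. Such a limit is real on the real axis, so it equals $\pm(z/r_*)^k$ with $2^{k-2}=\lim b_i$. Finally, $k\ge2$ because the $a_i$ are bounded.
\end{proof}

\begin{proposition}[Local structure]\label{prop:local}
If $\lambda=3$, the origin satisfies one of the alternatives of Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
Suppose first that $a(\ell)=0$ for some sufficiently small $\ell$. Then $\eta(\ell)=0$ by Lemma~\ref{lem:lower}, so $u^\ell=V$ for $t\le0$. For $|x|\le r_*$ and $|t|\le t_*$, the thickness vanishes at $t=0$, is positive for $t<0$, and is negative for $t>0$. Thus all free boundary points with $t<0$ are regular, and $u^\ell\ge V>0$ for $t>0$. At $t=0$ the contact set is the analytic graph of $g_+(\cdot,0)$. It has zero area, so all its points are singular. This is alternative (2).

Now suppose that $a(\ell)>0$ for all small $\ell$, and assume for contradiction that singular points accumulate at the origin.

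\smallskip
\noindent\textbf{Choice of the scales.}
By Proposition~\ref{prop:reduce}, there are dyadic scales $\ell=\ell_j\to0$ and singular points $(x_j,y_j,t_j)$ of $u^\ell$ such that
\[
r_*/4\le|x_j|\le r_*/2,\qquad t_j\to0,\qquad D_\ell\to-\alpha t\quad\text{for }t\le0 .
\]
We drop $\ell$ from the notation and pass to subsequences freely. Note that $a\to0$.

For $|x|\le r_*$, let $\tau(x)$ be the zero of $D(x,\cdot)$ in $(-t_*,t_*)$. Then $|\tau|\le Ca$. Since $\partial_{xt}D=o(1)$ for $|t|\le Ca$, we have $\partial_xD(x,\tau(x))=F'(x)+o(a)$. Lemma~\ref{lem:mono} therefore gives
\begin{equation}\label{eq:slope}
|\tau'|\le Ca,\qquad|\tau'(x_j)|\ge ca .
\end{equation}
For $t>\tau_j:=\tau(x_j)$, the function $V$ is positive on the vertical segment over $x_j$. Hence $t_j\le\tau_j$. Put
\[
r=\max\bigl\{a,(\tau_j-t_j)^{1/2}\bigr\}\to0,\qquad\varepsilon=\ell r,\qquad\mu=\lim\tau'(x_j)/r .
\]

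Rescale parabolically by the factor $r$ around the point $(x_j,g_+(x_j,\tau_j),\tau_j)$, where the two fronts meet. Then rotate by an angle $O(\ell)$, so that the normal to the upper front becomes $e_y$. Denote the new functions by $\tilde u$ and $\tilde V$. The rescaled singular points lie between the fronts, so they converge to a point $P=(0,0,\bar t)$ with $-1\le\bar t\le0$. By \eqref{eq:slope}, if $\mu=0$ then $a/r\to0$ and $\bar t=-1$.

\smallskip
\noindent\textbf{The limit of the sheets.}
At the meeting point, the two fronts make an angle $O(\ell a)=O(\varepsilon)$. By Lemma~\ref{lem:flat}(1) and Taylor's formula, $(\tilde V-p)/\varepsilon$ converges locally uniformly to a function $q^V$. This limit vanishes on $\{y=0\}$ and is a caloric polynomial on each side. The jump of $-\partial_yq^V$ across $\{y=0\}$ is
\[
\lim r^{-2}D(x_j+rx,\tau_j+r^2t)=\alpha(\mu x-t).
\]
Consequently, the even part of $q^V$ is
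\[
q^V_e=\tfrac\alpha2|y|\bigl(t-\mu x+y^2/6\bigr).
\]

\smallskip
\noindent\textbf{The limit of the solution.}
Over $x$ and at time $t$, the sheets overlap in an interval of length at most $C\ell(t-\tau(x))_+$. We apply \eqref{eq:overlap} in $[-r_*,r_*]\times[-1,1]$, starting at time $-\eta$. It bounds $u^\ell-V$ by the heat potential of the overlap, plus a boundary term. Fix $N$. For $t\le\tau_j+Nr^2$ and near the meeting point, \eqref{eq:gauss} and \eqref{eq:negl} bound the boundary term by
\[
C\ell\exp\Bigl(-\frac{c}{\eta+a+Nr^2}\Bigr)=o(\ell r^3).
\]
By \eqref{eq:slope}, the rescaled overlap lies in $\{t\ge-C(a/r)|x|\}$, and $a/r\le C|\mu|+o(1)$. Hence $(\tilde u-p)/\varepsilon$ is locally bounded. By Lemma~\ref{lem:crit}, it converges to a Signorini solution $q$ on $\R^3$ with $0\le q-q^V\le\Pi$, where
\[
\Pi(x,t)=C\int_{-\infty}^t\int_\R\frac{e^{-(x-x')^2/4(t-s)}}{t-s}\,\bigl(s+C|\mu||x'|\bigr)_+\,dx'\,ds .
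\]
The function $\Pi$ has polynomial growth. It is at most $Ce^{-c|t|}$ when $t\le-1$ and $|x|\le c|t|$, because then $|x-x'|\ge c|s|$ on the support of the integrand.

\smallskip
\noindent\textbf{The contradiction.}
If $\mu=0$, then $\Pi=0$ for $t\le0$. So $q_e=q_e^V$ satisfies (b) at $P=(0,0,-1)$.

If $\mu\ne0$, note that $q^V_e$ is invariant under $(x,t)\mapsto(x+\xi,t+\mu\xi)$. Apply \eqref{eq:unique} to $q_e$ and its translate, and let $s\to-\infty$. The bounds on $\Pi$ show that $q_e$ is invariant too. Thus $\partial_xq_e=-\mu\,\partial_tq_e$ for $y\ne0$. The function $\partial_tq_e$ is nonnegative. It is not identically zero before any given time, since $|q_e-q_e^V|\le\Pi$. Hopf's lemma gives $\partial_tq_e\ge c|y|$ locally, so (c) holds at $P$.

In both cases we contradict Lemma~\ref{lem:crit}. Hence the origin is isolated in $\Sigma$.
\end{proof}

It remains to establish the lower bound.

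\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Assume that $\eta=\eta(\ell)>0$ and $a(\ell)<\exp(-\eta^{-1/2})$. Define
\[
d_j=K^{-j}/10,\qquad m_j=m_0^{K^j},\qquad L_0=4,\qquad L_{j+1}=L_j-4d_j,
\]
and let $J_j=[-L_j+2d_j,L_j-2d_j]$. We choose first $K$ large, then $m_0$ small, and finally $\ell$ small. Note that $L_j\ge3$. We will show that every pair $(L_j,m_j)$ is admissible. This gives $\eta\le m_j\to0$, a contradiction.

Let $U^j_\pm$, $g^j_\pm$ and $\delta^j$ belong to the pair $(L_j,m_j)$. Together with admissibility, we prove by induction that the following hold for $x\in J_j$, with fixed constants $c_1,C_0,C_1$.
\begin{enumerate}
\item[(i)] $U^j_\pm$ is $2^{-j}C_0\ell$-flat in a cylinder $Q_{d_j}((x,y_\pm),0)$, in a direction within $(1-2^{-j})C_1\ell$ of $\pm e_y$.
\item[(ii)] The description \eqref{eq:graph} holds on the whole vertical segment over $x$, for $-m_j\le t\le0$.
\item[(iii)] $|g^j_\pm|\le(2-2^{-j})C_0\ell$ and $\partial_t\delta^j\le-(1+2^{-j})c_1\ell$, for $-m_j\le t\le0$.
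\end{enumerate}
For $j=0$, these statements follow from \eqref{eq:sheets}, Lemma~\ref{lem:flat} and Lemma~\ref{lem:thick}(1). For the last inequality, the proof of Lemma~\ref{lem:thick}(2) gives $\partial_t\delta^0\le-c\ell$ at time $-m_0$. This bound persists up to time $0$, with a smaller $c$, since $|\partial_{tt}\delta^0|\le C\ell$ and $m_0$ is small. We now assume the statements for $j$.

\smallskip
\noindent\textbf{The thickness is small near the center.}
We have $\eta\le m_j$, so the sheets $U^j_\pm$ agree with those of $(1,\eta)$ in $R_1$ for $t\le-m_j$. By \eqref{eq:gauss} and Lemma~\ref{lem:flat}(3), for $|x|\le r_*$ we obtain
\[
|\delta^j(x,0)|\le\ell\bigl(a(\ell)+Ce^{-c/m_j}\bigr)\le C\ell\exp(-m_j^{-1/2}).
\]

\smallskip
\noindent\textbf{The thickness is small on all of $J_j$.}
By (i), the sheets are $C\ell$-flat at scale $d_j$ in the directions $\pm e_y$. By (iii) and Lemma~\ref{lem:flat}(2), the function $\delta^j(\cdot,0)$ is therefore holomorphic and bounded by $C\ell$ in the complex $cd_j$-neighborhood of $J_j$. Apply the two-constants theorem along a chain of at most $C/d_j$ discs. This gives
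\begin{equation}\label{eq:small}
|\delta^j(x,0)|\le C\ell\exp\bigl(-e^{-CK^j}m_j^{-1/2}\bigr)\le C\ell\exp(-m_j^{-1/4}),\qquad x\in J_j,
\end{equation}
provided $m_0\le e^{-4C}$.

\smallskip
\noindent\textbf{The holes are delayed.}
Since $m_{j+1}=m_j^K$, the bound \eqref{eq:small} is much smaller than $\ell m_{j+1}$. By (iii) and monotonicity in time,
\[
\delta^j\ge\tfrac12c_1\ell\,m_{j+1}\quad\text{on }J_j,\ \text{ for }t\le-m_{j+1}.
\]
By (ii) and \eqref{eq:overlap}, the difference $u^\ell-U^j_+-U^j_-$ is then subcaloric over $J_j$ up to time $-m_{j+1}$. It vanishes for $t\le-m_j$. By \eqref{eq:gauss}, it is at most
\[
E=C\ell\exp(-d_j^2/4m_j)\quad\text{for }|x|\le L_j-3d_j,\ |y|\le\tfrac12 .
\]
For $|x|\le L_{j+1}$, consider the midpoint between the two fronts at time $-m_{j+1}$. By \eqref{eq:small}, its distance to either front is a small fraction of $d_j$. Also, $E/d_j$ is much smaller than $\ell m_{j+1}$. So Lemma~\ref{lem:sep} applies with $d=d_j/8$, and $u^\ell$ vanishes at all these midpoints. They form a continuous graph across $R_{L_{j+1}}$. Hence $(L_{j+1},m_{j+1})$ is admissible.

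\smallskip
\noindent\textbf{The new sheets.}
In $R_{L_{j+1}}$, the new sheets agree with the old ones for $t\le-m_j$. By \eqref{eq:sheets},
\begin{equation}\label{eq:close}
|U^{j+1}_\pm-U^j_\pm|\le C\ell m_j\quad\text{for }t\le0 .
\end{equation}
Let $x\in J_{j+1}$. By the remark after Lemma~\ref{lem:flat}, the sheet $U^j_\pm$ is $CK^{-1}2^{-j}C_0\ell$-flat in $Q_{d_{j+1}}((x,g^j_\pm(x,0)),0)$. The direction changes by at most $C2^{-j}C_0\ell$. By \eqref{eq:close}, passing to $U^{j+1}_\pm$ increases the flatness by at most $C\ell m_j/d_{j+1}^2$. This proves (i) for $j+1$, if $K$ is large and $m_0$ is small.

Next, Lemma~\ref{lem:flat}(3) and \eqref{eq:close} bound $g^{j+1}_\pm-g^j_\pm$ and its time derivative by $C\ell m_j/d_{j+1}^3$. For small $m_0$, this gives (iii).

Finally, we check (ii) for the upper sheet; the lower one is symmetric. Within distance $d_{j+1}/3$ of the front, it follows from Lemma~\ref{lem:flat}. Above that range, $U^{j+1}_+\ge U^j_+(\cdot,-m_j)>0$. Below it, $U^{j+1}_+=0$ by \eqref{eq:close} and \eqref{eq:nondeg}, applied in cylinders of radius $d_{j+1}/8$ where $U^j_+$ vanishes. Near the bottom side of the rectangle, the same argument applies because $U^{j+1}_+$ has zero boundary values there. This completes the induction.
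\end{proof}

\subsection{Compactness and finiteness of singular times}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the blow-up is positive definite, we apply Proposition~\ref{prop:nondeg}. Otherwise, after a translation and a rotation, the blow-up is $y^2/2$. If $\lambda<3$, the point is isolated by Proposition~\ref{prop:reduce}. If $\lambda=3$, we apply Proposition~\ref{prop:local}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main}, the time coordinate is locally constant on $\Sigma$. It therefore takes finitely many values on the compact set $\Sigma\cap\mathcal K$. Under the second hypothesis, $\Sigma\cap\{t_1\le t\le t_2\}$ is compact, because the contact set decreases in time. By Theorem~\ref{thm:main}, it is the disjoint union of a finite set and a compact analytic one-manifold without boundary.
\end{proof}

\appendix

\section{Details on flat solutions}\label{app:flat}

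\begin{proof}[Proof of Lemma~\ref{lem:flat}]
We start from the classical regularity theorem \cite{C77,KN77,CPS}. If $\sigma_0$ is small, then in $Q_{7/8}$ the positivity set is the supergraph of a smooth function $g$, and $U$ is smooth up to this graph, with universal bounds on all derivatives. By compactness, the derivatives of $g$ and $U-p$ up to any fixed order are small when $\sigma_0$ is small.

\smallskip
\noindent\textbf{The hodograph transform.}
Since $\partial_{yy}U$ is close to $1$, the relation $\partial_yU(x,\psi,t)=\zeta$ defines a function $\psi(x,\zeta,t)$ for $\zeta\ge0$, with $\psi(x,0,t)=g(x,t)$. The function $\partial_yU$ is caloric in $\{U>0\}$, and $D^2U=\nu\otimes\nu$ on the free boundary, where $\nu$ is the unit normal. Hence
\begin{equation}\label{eq:hodo}
\psi_t=\psi_{xx}-2\frac{\psi_x}{\psi_\zeta}\psi_{x\zeta}+\frac{1+\psi_x^2}{\psi_\zeta^2}\psi_{\zeta\zeta},\qquad\quad\psi_\zeta=1+\psi_x^2\ \text{ on }\{\zeta=0\}.
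\end{equation}

\smallskip
\noindent\textbf{Differences.}
The function $\psi-\psi'$ solves a homogeneous linear parabolic problem with an oblique boundary condition and uniformly smooth coefficients. On successively larger cylinders, we therefore have
\[
\|\psi-\psi'\|_{C^k}\le C_k\|\psi-\psi'\|_{L^2}\le C_k\|\partial_yU-\partial_yU'\|_{L^2}\le C_k\sup_{Q_1}|U-U'| .
\]
The last step is Caccioppoli's inequality. This proves (3). Taking $U'=\frac12y_+^2$, for which $\psi'=\zeta$, proves (1).

\smallskip
\noindent\textbf{Analyticity.}
Let $\phi=\psi-\zeta$. By \eqref{eq:hodo}, it solves the Neumann problem for the heat equation, up to analytic terms that are at least quadratic in its derivatives. Fix $t_1\in(-\frac14,0]$. Let $\vartheta$ be a cutoff function with support of fixed small size, equal to $1$ at $(0,0,t_1)$. For small real $z$, put
\[
v_z(x,\zeta,t)=\phi(x+z\vartheta,\zeta,t)-\phi(x,\zeta,t).
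\]
The function $\phi+v_z$ satisfies the same equations as $\phi$, with the derivatives replaced by vector fields whose coefficients are rational in $z$. Thus $v_z$, extended by zero, solves
\[
\partial_tv-\Delta v=\tilde\vartheta\,\mathcal N(z,v),\qquad\partial_\zeta v|_{\zeta=0}=\tilde\vartheta\,\mathcal B(z,v),\qquad v|_{t=-1}=0
\]
in the half-plane. Here $\tilde\vartheta$ is a cutoff equal to $1$ on the support of $\vartheta$.

The maps $\mathcal N$ and $\mathcal B$ are holomorphic for small $z\in\mathbb C$ and small complex-valued $v$ in the parabolic H\"older space $C^{2+1/2}$. They take values in $C^{1/2}$ and $C^{1+1/2}$, respectively. They are $O(\sigma)$ at $v=0$, and their Lipschitz constants in $v$ are $O(|z|+\sigma+\|v\|)$. By the Schauder estimates and the contraction principle, there is a unique small solution for $|z|\le r_0$. It is holomorphic in $z$ and has norm $O(\sigma)$. For real $z$ it coincides with $v_z$. Since $v_z(0,0,t_1)=g(z,t_1)-g(0,t_1)$, this proves (2).
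\end{proof}

\section{Compactness and the regularity criterion}\label{app:crit}

\begin{proof}[Proof of Lemma~\ref{lem:crit}]
Let $w_j=(u_j-p)/\varepsilon_j$.

\smallskip
\noindent\textbf{Compactness.}
The functions $|\partial_xw_j|$ and $\partial_tw_j$ are subcaloric, as limits of difference quotients of solutions. The first is locally bounded in $L^2$ by Caccioppoli's inequality. The second is nonnegative, hence locally bounded in $L^1$. So both are locally bounded.

Since $w_j$ is supercaloric, its mollification $w_j^s$ in $(x,t)$ at scale $s$ satisfies $\partial_{yy}w^s_j\le C/s$. Thus $|\partial_yw^s_j|\le C/s$ locally, while $|w_j-w_j^s|\le Cs$. This gives equicontinuity.

Any limit $q$ is supercaloric and is nonnegative on $\{y=0\}$. Near a point where $y\ne0$ or $q>0$, we have $u_j>0$ for large $j$. There $q$ is caloric and the convergence is smooth. So $q$ is a Signorini solution, and case (a) is proved.

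In the remaining cases we shrink the neighborhood of $P$ as needed.

\smallskip
\noindent\textbf{Case (b).}
With $b=\partial_yq_o(P)$, we have $q\le by-c|y|/2$. Hence $u_j\le U_++U_-+o(\varepsilon_j)$, where
\[
U_\pm=\tfrac12\bigl(\pm(y+b\varepsilon_j)-c\varepsilon_j/2\bigr)_+^2 .
\]
By Lemma~\ref{lem:sep}, $u_j$ vanishes near $P$ on the strip $|y+b\varepsilon_j|\le c\varepsilon_j/4$. This strip contains the stated surface. The parts of $u_j$ above and below it are flat solutions, so all free boundary points are regular by Lemma~\ref{lem:flat}.

\smallskip
\noindent\textbf{Case (c).}
After a reflection, we may assume that the sign is positive. Let $b$ satisfy $|b-\partial_{xy}q_o(P)|\le c/4$, and put
\[
f=\varepsilon_j^{-1}\partial_xu_j-b\,\partial_yu_j .
\]
This function is uniformly bounded, is caloric in $\{u_j>0\}$, and vanishes on the contact set. For fixed $s>0$ and large $j$, we have $f\ge c|y|/2$ where $|y|\ge s$. So the negative part of $f$ is subcaloric and supported in $\{|y|\le s\}$. By the mean value inequality, $f\ge-Cs$ in a smaller neighborhood that does not depend on $s$.

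Fix a small $r>0$, and let $(X_0,t_0)\in\{u_j>0\}$ be close to $P$. The function
\[
f-\tfrac c2\Bigl(u_j-\tfrac15\bigl(|X-X_0|^2+t_0-t\bigr)\Bigr)
\]
is caloric in $\{u_j>0\}\cap Q_r(X_0,t_0)$ and is nonnegative on the free boundary. If $s$ is small compared with $r^2$, it is also nonnegative on the parabolic boundary of the cylinder. Indeed, $u_j\le|y|$ where $|y|\ge s$, and $u_j\le s^2$ where $|y|\le s$. The maximum principle gives $f(X_0,t_0)\ge0$.

As $b$ varies, we find that $u_j$ is nondecreasing near $P$ along an open cone of spatial directions. No nonzero quadratic form has this property. Hence $u_j$ has no singular point there.
\end{proof}

\end{document}
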